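# Quantitative unique continuation for waves on Anosov surfaces in large time. Application to the optimal cost of approximate control

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the cost of observing waves from an arbitrary open set depends jointly on the frequency $\mu$ and the time $T$. On a closed analytic surface with Anosov geodesic flow, we prove upper and lower bounds of the form $\exp(C\mu e^{-\chi T})$. The critical value of $\chi$ is the least Lyapunov exponent of the geodesics that avoid the observation region. In curvature $-1$, both bounds hold with $\chi=1$.

It follows that any datum can be steered to an $\varepsilon$-neighborhood of zero at cost $C\exp(Ce^{-\chi T}/\varepsilon)$.

For smooth metrics, we identify the logarithmic time at which the cost becomes bounded.

## 1. Introduction and main results

Let $M$ be a closed connected Riemannian manifold and $\omega\subset M$ a nonempty open set. We ask how small a solution of
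$$\partial_t^2u-\Delta u=0,\qquad (u,\partial_tu)|_{t=0}=U_0 \tag{1.1}$$
can be on $(0,T)\times\omega$. Solutions are complex valued, and $\mathcal H^s=H^s(M)\times H^{s-1}(M)$. For $\mu\ge1$, let $\mathfrak C(T,\mu)\in[0,\infty]$ be the best constant in
$$\|U_0\|_{\mathcal H^0}\le \mathfrak C(T,\mu)\,\|u\|_{L^2((0,T)\times\omega)}+\mu^{-1}\|U_0\|_{\mathcal H^1}. \tag{1.2}$$
It decreases with $T$ and increases with $\mu$. By duality, it measures the cost of approximate control with precision $1/\mu$.

Under the geometric control condition, $\mathfrak C$ is bounded in $\mu$ [BLR]. Without it, unique continuation still holds for $T>2\mathcal L$, where $\mathcal L=\sup_x\operatorname{dist}(x,\omega)$, by the theorem of Tataru, Robbiano–Zuily and Hörmander [T, RZ, H]. Its quantitative form is
$$\mathfrak C(T,\mu)\le C_T\,e^{\kappa_T\mu}\qquad\text{for }T>2\mathcal L. \tag{1.3}$$
This is due to Lebeau [Le] for analytic metrics and to Laurent and Léautaud [LL19] for smooth ones; see [LL22, §5.3] for the $L^2$ observation used here. In the analytic case, Lebeau also showed that the growth is exponential when some ray misses $\overline\omega$.

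The best exponent in (1.3) is the constant $\mathfrak K_{wave}(\omega,T)$ of [LL21]. The proofs of (1.3) do not describe how it improves with $T$. Allibert studied this question by separation of variables on surfaces of revolution [A98, A99], and found a power law on the cylinder.

A different theory applies when the geodesic flow is chaotic. Dyatlov and Jin [DJ], and then Dyatlov, Jin and Nonnenmacher [DJN], proved that eigenfunctions on Anosov surfaces are observable from every open set. Their proofs use the fractal uncertainty principle of Bourgain and Dyatlov [BD]. As noted by Jin [J], such estimates give observability of waves of frequency $\mu$ in time $C\log\mu$, for some large constant $C$.

To our knowledge, the cost between these two regimes was unknown, as was the optimal constant in front of $\log\mu$. We determine both.

### 1.1. The wave equation

From now on, $M$ is a **surface whose geodesic flow $\varphi_t$ is Anosov**, for example a surface of negative curvature. Let $\pi:T^*M\to M$ be the projection. An invariant probability measure $\mathfrak m$ on $S^*M$ has the Lyapunov exponent
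$$\chi(\mathfrak m)=\lim_{t\to\infty}\frac1t\int\log\|d\varphi_t\|\,d\mathfrak m .$$
With $\inf\emptyset=+\infty$, set
$$\chi_-=\inf\{\chi(\mathfrak m):\pi(\operatorname{supp}\mathfrak m)\cap\omega=\emptyset\},\qquad
\chi_+=\inf\{\chi(\mathfrak m):\pi(\operatorname{supp}\mathfrak m)\cap\overline\omega=\emptyset\}.$$
Then $0<\chi_-\le\chi_+$. The two numbers differ only through geodesics that graze $\omega$. For instance, $\chi_+(B(x,r))\le\chi_-(B(x,r'))$ if $r<r'$, so they agree on balls for all but countably many radii.

**Theorem 1.1 (Optimal cost for waves).** *Assume that the metric is analytic.*

1. *If $0<\chi<\chi_-$ and $T_*>2\mathcal L$, there is $C$ such that*
$$\mathfrak C(T,\mu)\le C\exp\big(C\mu e^{-\chi T}\big)\qquad\text{for all }T\ge T_*,\ \mu\ge1.$$
2. *If $\chi>\chi_+$, there are $c,C>0$ such that*
$$\mathfrak C(T,\mu)\ge c\exp\big(c\mu e^{-\chi T}\big)\qquad\text{for all }T>0,\ \mu\ge Ce^{\chi T}.$$

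*In curvature $-1$, item 1 holds with $\chi=1$. So does item 2, as soon as some complete geodesic stays at positive distance from $\omega$.*

In particular, if $\chi_-=\chi_+<\infty$, then $T^{-1}\log\mathfrak K_{wave}(\omega,T)\to-\chi_-$. On a hyperbolic surface observed from a small ball, $\mathfrak K_{wave}(\omega,T)\asymp e^{-T}$ for large $T$.

The transition to a bounded cost does not require analyticity.

**Theorem 1.2 (Optimal observation time).** *Assume that the metric is smooth.*

1. *If $0<\chi<\chi_-$, there are $T_0,C$ such that $\mathfrak C(T,\mu)\le C$ whenever $T\ge T_0+\chi^{-1}\log\mu$.*
2. *If $\chi>\chi_+$, then $\mathfrak C(\chi^{-1}\log\mu,\mu)$ grows faster than every power of $\mu$.*

Let $\Pi_\mu$ be the spectral projector of $\sqrt{-\Delta}$ on $[0,\mu]$. The upper bounds have the following dual form.

**Theorem 1.3 (Cost of approximate control).** *Let $0<\chi<\chi_-$, or let $\chi=1$ in curvature $-1$. There are $T_0,C$ with the following property. Let $\mu\ge1$. Let $T\ge T_0$ if the metric is analytic, and $T\ge T_0+\chi^{-1}\log\mu$ if it is only smooth. For every $Y_0\in\mathcal H^1$ there is a control $F$ with*
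$$\|F\|_{L^2((0,T)\times\omega)}\le C\exp\big(C\mu e^{-\chi T}\big)\|Y_0\|_{\mathcal H^1}$$
*such that the solution $Y=(y,\partial_ty)$ of $\partial_t^2y-\Delta y=\mathbb 1_\omega F$, $Y(0)=Y_0$, satisfies*
$$\Pi_\mu Y(T)=0,\qquad \|Y(T)\|_{\mathcal H^1}\le C\|Y_0\|_{\mathcal H^1}.$$
*In particular, $\|Y(T)\|_{\mathcal H^0}\le C\mu^{-1}\|Y_0\|_{\mathcal H^1}$.*

### 1.2. The semiclassical estimate

Write $A=\sqrt{-\Delta}$ and $U(t)=e^{-itA}$. All the upper bounds come from the next result.

**Theorem 1.4.** *Let $\chi$ be as in Theorem 1.3. There are $T_1,h_0,C>0$ such that, for $0<h\le h_0$ and $f=\mathbb 1_{[1/2,2]}(hA)f$,*
$$\|f\|_{L^2(M)}\le C\exp\big(Ce^{-\chi T}/h\big)\,\|U(\cdot)f\|_{L^2((0,T)\times\omega)}.$$
*Here $T\ge T_1$ in the analytic case, and $T\ge T_1+\chi^{-1}\log(1/h)$ in the smooth case.*

We do not treat higher dimensions, and we do not know whether Theorem 1.1 holds for smooth metrics. Theorem 1.4 also lacks the time-averaging factor of the estimate in [J], so it does not contain the uniform eigenfunction bounds of [DJ, DJN].

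### 1.3. Idea of the proof

We work at time $T/2$ and at the scale $\sqrt\theta$ in phase space, where $\theta\approx\max(e^{-\chi T},h)$.

**Propagation.** Suppose a ball of radius $r$ reaches $\omega$ before the flow has stretched it to unit size. Then the solution is observed on this ball, up to an error $e^{-cr^2/h}$. We prove this by following Gaussian packets along pseudo-orbits. Long-time propagation of a single packet is classical [CR, HJ]. Here we need an $L^2$ statement, uniform in time, at the local expansion rate.

**Holes.** Near every point, the observed region contains intervals of all sizes above $\sqrt\theta$, in both the stable and the unstable directions. This porosity, and its use through an uncertainty principle, come from [DJ, DJN].

**Complex analysis.** After rescaling, the solution becomes a function of one variable. It nearly vanishes on many holes, and its Fourier transform nearly vanishes on one interval. In place of the fractal uncertainty principle, we use a quantitative form of Beurling's gap theorem [Be] (see also [P, Lecture 9]). Only boundedly many scales are needed. This gives the sharp dependence on $T$, and it requires only continuity of the stable and unstable directions.

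## 2. Preliminaries

### 2.1. Notation

Unmarked norms are $L^2$ norms. A quantity is *negligible* if it is $O(e^{-c/h})$ for some $c>0$ in the analytic case, and $O(h^\infty)$ in the smooth case. We write $\varrho_h$ for any such quantity. Note that $h^{-C}\varrho_h$ is again negligible.

Let $\Sigma_b=\{b^{-1}\le|\xi|\le b\}$, and let $d$ be the Sasaki distance on $T^*M$. At $\rho=(x,\xi)$ we use normal coordinates $(y_1,y_2)$ centered at $x$, in which $\xi=(|\xi|,0)$. The dual variables are $(\eta_1,\eta_2)$. The notation $\rho+w$ refers to these coordinates.

### 2.2. The geodesic flow

We extend $\varphi_t$ as the Hamiltonian flow of $p=|\xi|$. In the above coordinates, $d\varphi_t$ is the identity on the $(y_1,\eta_1)$-plane. The $(y_2,\eta_2)$-plane has a symplectic basis $e_u,e_s$, with $|e_u|=1$, continuous up to sign, such that
$$d\varphi_t\,e_u=j_t\,e_u,\qquad d\varphi_t\,e_s=j_t^{-1}e_s .$$
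Put $J_t(\rho)=\|d\varphi_t(\rho)\|\ge1$. On $\Sigma_6$ we have $J_t\asymp\max(|j_t|,|j_t|^{-1})$. For some $\gamma>0$, and for $st\ge0$,
$$J_{t+s}(\rho)\asymp J_t(\rho)J_s(\varphi_t\rho),\qquad J_{-t}(\varphi_t\rho)\asymp J_t(\rho),\qquad J_t\ge ce^{\gamma|t|}. \tag{2.1}$$
Every strong stable or unstable leaf is dense in $S^*M$ [An]. By compactness, every sufficiently long arc of such a leaf passes over any given nonempty open subset of $M$. See [DJN, §2.1] for these facts.

**Lemma 2.1.** *Let $\chi$ be as in Theorem 1.3. There are a nonempty open set $\omega_0\Subset\omega$ and $c>0$ such that $J_t(\rho)\ge ce^{\chi|t|}$ whenever $\rho\in\Sigma_6$ and the geodesic from $\rho$ misses $\omega_0$ between the times $0$ and $t$.*

*Proof.* In curvature $-1$ we have $J_t\asymp e^{|t|}$. In general, exhaust $\omega$ by open sets $\omega^k\Subset\omega$. If the claim fails, there are orbit segments of length $t_k$ that miss $\omega^k$ and satisfy $J_{t_k}\le k^{-1}e^{\chi t_k}$. Then $t_k\to\infty$. A weak limit $\mathfrak m$ of their normalized length measures is invariant and gives no mass to $\pi^{-1}(\omega)$. Since $\log|j_t|$ is the orbit integral of a continuous function, $\chi(\mathfrak m)\le\chi$. This contradicts $\chi<\chi_-$. ∎

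Fix $\tau>0$ so small that the sets $\omega_i=\{\operatorname{dist}(\cdot,\omega_0)<i\tau\}$ satisfy $\omega_5\subset\omega$. Put $\delta=\gamma\tau/2$.

**Lemma 2.2.** *There are $C_1,\varepsilon_1>0$ such that the following holds if $\rho\in\Sigma_4$, $k\in\mathbb N$ and $rJ_{k\tau}(\rho)\le\varepsilon_1$.*

1. *If $d(\alpha_0,\rho)\le r$ and $d(\alpha_{i+1},\varphi_\tau\alpha_i)\le re^{\delta i}$ for $i<k$, then for $i\le k$,*
$$\alpha_i\in\Sigma_5,\qquad d(\alpha_i,\varphi_{i\tau}\rho)\le C_1rJ_{i\tau}(\rho)\le\tau .$$
2. *If $d(\rho',\rho)\le r$, then $J_{k\tau}(\rho')\le C_1J_{k\tau}(\rho)$.*

*The same holds backward in time.*

*Proof.* Let $w_i$ be the displacement from $\varphi_{i\tau}\rho$ to $\alpha_i$. Write $D_i=d\varphi_\tau(\varphi_{i\tau}\rho)$ and $J^i=J_{i\tau}(\rho)$. Then
$$w_{i+1}=D_iw_i+O(|w_i|^2+re^{\delta i}).$$
By (2.1), $\|D_{l-1}\cdots D_i\|\le CJ^l/J^i$. Hence
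$$|w_l|\le CJ^l\Big(r+\sum_{i<l}\frac{|w_i|^2+re^{\delta i}}{J^i}\Big).$$
Moreover, $\sum_{i\le k}J^i\le CJ^k$ and $\sum_i e^{\delta i}/J^i\le C$. If $|w_i|\le C_1rJ^i$ for $i<l$, we get $|w_l|\le C(1+C_1^2\varepsilon_1)rJ^l$. Item 1 follows by induction, with $C_1$ large and then $\varepsilon_1$ small.

Along the orbit of $\rho'$, the differentials are $D_i+O(|w_i|)$, and $\sum|w_i|\le C\varepsilon_1$. The same expansion and Grönwall's lemma give item 2. ∎

### 2.3. Gaussian wave packets

A *Gaussian* with center $(x,\xi)$ is a function given in a chart by
$$\psi(y)=\lambda h^{-1/2}\zeta(y)\exp\Big(\frac ih\Big(\xi\cdot(y-x)+\frac12Q(y-x)\cdot(y-x)\Big)\Big).$$
Here $Q$ is symmetric with $\operatorname{Im}Q>0$, and the cutoff $\zeta$ equals $1$ near $x$. Its *shape* is the positive Lagrangian plane $\{(w,Qw)\}$ in the complexified tangent space of $T^*M$ at the center.

A family of Gaussians is *bounded* if $\lambda,\zeta,Q$ and the chart range over compact sets, and $\zeta=1$ on a ball of fixed radius about $x$. We only use normal coordinates and the charts of a fixed finite atlas. These charts are analytic when the metric is.

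Choose open sets $V_j'\Subset V_j$, relatively compact in the charts of the atlas, such that the $V_j'$ cover $M$. Let $\mathcal P$ be the disjoint union of the sets $\Sigma_6\cap\pi^{-1}(V_j)$. Equip it with $dm=(2\pi h)^{-2}d\rho$, where $d\rho$ is the symplectic volume. When measuring distances, we identify a point of $\mathcal P$ with its image in $T^*M$.

For $\alpha\in\mathcal P$, let $e_\alpha$ be the Gaussian with center $\alpha$ in the corresponding chart, with $Q=iI$ and $\lambda=\pi^{-1/2}$. Its cutoff is supported within distance $\tau$ of $\pi\alpha$. Set
$$\mathcal Sb=\int_{\mathcal P}b(\alpha)e_\alpha\,dm(\alpha),\qquad \mathcal Tf(\alpha)=\langle f,e_\alpha\rangle .$$
By the Euclidean Plancherel formula for Gaussians, $\mathcal S$ and $\mathcal T=\mathcal S^*$ are bounded uniformly in $h$.

As in [LL19], we regularize frequency cutoffs by a Gaussian. For a compact interval $I\subset(0,\infty)$, put
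$$m_I(s)=(2\pi h)^{-1/2}\int_Ie^{-(s-E)^2/2h}\,dE .$$
Then
$$m_I(ih\partial_t)w(t)=\frac1{2\pi h}\int_I\int_{\mathbb R}w(t+s)\,e^{iEs/h-s^2/2h}\,ds\,dE. \tag{2.2}$$
The kernel is $O(h^{-1}e^{-s^2/2h})$. If $I$ is replaced by $\mathbb R$, the right side equals $w(t)$.

**Lemma 2.3.** *Let $\mathcal K$ be a compact set of shapes. There is $c_0>0$, depending only on $\mathcal K$, with the following property. Let $\psi$ range over a bounded family of Gaussians, with center $\rho\in\Sigma_5$ and shape $\Lambda$. Let $|t|\le S$, and assume $d\varphi_t\Lambda\in\mathcal K$. Then*
$$U(t)\psi=\mathcal Sb+O_{L^2}(\varrho_h),\qquad |b(\alpha)|\le C\exp\big(-c_0\,d(\alpha,\varphi_t\rho)^2/h\big).$$
*The constant $C$ and the remainder may depend on the family and on $S$.*

The independence of $c_0$ from the initial shape will be essential in Section 4.

*Proof.* We first treat the analytic case. Uniformity in the parameters follows from compactness.

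*Construction of a beam.* This is the analytic WKB method [Sj]. Let $\phi_0$ be the phase of $\psi$, and let $X(t,w)$ be the base point of $\varphi_t(w,\partial\phi_0(w))$ for the complexified flow. The plane $d\varphi_t\Lambda$ is positive, hence transverse to the fiber. So $(t,w)\mapsto(t,X(t,w))$ is biholomorphic near $[-S-2,S+2]\times\{x\}$.

By homogeneity, $\phi(t,X(t,w))=\phi_0(w)$ solves $\partial_t\phi+p(y,\partial_y\phi)=0$. At $x(t)=\pi\varphi_t\rho$, its two-jet is that of a Gaussian with center $\varphi_t\rho$ and shape $d\varphi_t\Lambda$.

Use the coordinates $(t,w)$ and remove an integrating factor. The transport equations for $\partial_t^2-\Delta$ become
$$a_0=1,\qquad \partial_ta_{k+1}=\mathcal Da_k,\qquad a_{k+1}|_{t=0}=0,$$
where $\mathcal D$ is a second order operator with holomorphic coefficients. Let $|\cdot|_*$ be the gauge of a thin, convex, symmetric complex neighborhood of $[-S-2,S+2]$. Put $\mathsf d=1-|t|_*-|w-x|/\delta_0$, with $\delta_0$ small.

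If $|a_k|\le B_k\mathsf d^{-k}$ on $\{\mathsf d>0\}$, Cauchy's inequalities give $|\mathcal Da_k|\le C(k+2)^2B_k\mathsf d^{-k-2}$. Integration from $0$ to $t$ then gives $B_{k+1}\le C(k+2)B_k$. Hence $|a_k|\le C^{k+1}k!$ near $[-S-1,S+1]\times\{x\}$.

Sum the series $\sum h^ka_k$ over $k\le1/(eCh)$, restore the integrating factor, and cut off to a thin tube. We obtain $v=h^{-1/2}\zeta_1ae^{i\phi/h}$, where $a$ is bounded and holomorphic near the ray. Both $(\partial_t^2-\Delta)v$ and $v(0)-\psi$ are negligible.

*The beam has positive frequency.* Take $I=[1/8,8]$, $|t|\le S$, and $y$ near $x(t)$. The function $s\mapsto v(t+s,y)$ is holomorphic near $0$, where $-\operatorname{Re}\partial_t\phi\in[1/6,6]$.

In the inner integral of (2.2), cut off to small $|s|$. Move the contour upward if $E\ge8$, and downward if $E\le1/8$. After two integrations by parts, the integral is $O((1+E^2)^{-1}\varrho_h)$ for $E\notin I$. For the other points $y$, this bound holds because $v$ and its derivatives are negligible.

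Let $\tilde v$ be the exact wave with the Cauchy data of $v$. It differs negligibly from $v$ for $|t|\le S+1$. Therefore $m_I(ih\partial_t)\tilde v(t)=v(t)+O(\varrho_h)$.

Now $m_I$ and $m_I'$ are exponentially small on $(-\infty,0]$. The eigenfunction expansion of $\tilde v$ thus gives $m_I(ih\partial_t)\tilde v(t)=U(t)f_0+O(\varrho_h)$ for some $f_0$. Evaluating at $t=0$, we conclude that $U(t)\psi=v(t)+O(\varrho_h)$.

*Expansion of the beam.* Work in a chart of the atlas with $x(t)\in V_j'$, and write $\varphi_t\rho=(x_1,\xi_1)$. On a small complex ball about $x_1$,
$$|v(t,y+i\eta)|\le Ch^{-1/2}\exp\Big(\frac1h\big(-\xi_1\cdot\eta-\kappa|y-x_1|^2+\kappa^{-1}|\eta|^2\big)\Big). \tag{2.3}$$
The radius depends on the family, but $\kappa\in(0,1]$ depends only on $\mathcal K$. Outside the ball, $v(t)$ is exponentially small.

Let $b(x',\xi')$ be the Euclidean scalar product of $v(t)$ with the standard Gaussian at $(x',\xi')$, taken without cutoff. Near $x_1$, shift the contour in the direction of $\xi_1-\xi'$. Take the shift of length $\kappa|\xi_1-\xi'|/4$, capped at a small constant. The real part of the exponent is then at most $h^{-1}$ times
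$$-\tfrac58|\eta|\,|\xi_1-\xi'|-\kappa|y-x_1|^2-\tfrac12|y-x'|^2 .$$
This gives the stated bound on $b$ in a small fixed ball about $(x_1,\xi_1)$, and $|b|\le Ce^{-c/h}$ outside it.

The exterior part is also negligible in $L^2(dm)$. Indeed, use the uniform bound where $|x'|+|\xi'|\le e^{c'/h}$, with $c'$ small, and use $\|(|x'|+|\xi'|)b\|\le C$ elsewhere. The Euclidean inversion formula now proves the lemma.

*The smooth case.* For each $q$, the Gaussian beam construction [Ra, CR] gives $U(t)\psi=h^{-1/2}\zeta_1ae^{i\phi/h}+O(h^q)$. Here $a$ and $\phi$ are polynomials in $y$, and $\phi$ has the same two-jet as before. Estimate (2.3) holds on a ball depending on $q$, with $C$ and $\kappa$ independent of $q$ once $h\le h_q$. The expansion above therefore applies. Let $q$ increase slowly as $h\to0$. ∎

## 3. Propagation for long times

### 3.1. Following pseudo-orbits

**Lemma 3.1.** *There are $C,c_1>0$ such that the following holds for $r\ge\sqrt h$. Let $b=\sum_kb_k\in L^2(\mathcal P)$. Assume that the $b_k$ are carried by disjoint sets $Z_k$ over $\Sigma_4$, and that $rJ_{k\tau}\le\varepsilon_1$ on $Z_k$. Then*
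$$\mathcal Sb=\sum_kU(-k\tau)w_k+\mathcal R,\qquad \|w_k\|\le C\|b_k\|,\qquad \|\mathcal R\|\le\big(Ce^{-c_1r^2/h}+\varrho_h\big)\|b\| .$$
*Each $w_k$ is supported within distance $2\tau$ of $\pi\varphi_{k\tau}(Z_k)$. The same holds backward in time.*

*Proof.* By (2.1), only indices $k\le C\log(1/h)$ occur. For $\alpha$ over $\Sigma_5$, Lemma 2.3 gives
$$U(\tau)e_\alpha=\mathcal SK(\cdot,\alpha)+O(\varrho_h),\qquad |K(\alpha',\alpha)|\le Ce^{-c\,d(\alpha',\varphi_\tau\alpha)^2/h}.$$
Let $K_i$ be the operator obtained by restricting this kernel to $d(\alpha',\varphi_\tau\alpha)\le re^{\delta i}$. Put $E_i=U(\tau)\mathcal S-\mathcal SK_i$. On functions carried over $\Sigma_5$, Schur's test gives a constant $B\ge1$ such that
$$\|K_i\|\le B,\qquad \|E_i\|\le C\exp\big(-c_1r^2e^{2\delta i}/h\big)+\varrho_h .$$

Write $K^{(i)}=K_{i-1}\cdots K_0$ and $w_k=\mathcal SK^{(k)}b_k$. For $i\le k$, the function $K^{(i)}b_k$ is carried by endpoints of the pseudo-orbits of Lemma 2.2. These lie over $\Sigma_5$, and the support property of $w_k$ follows.

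Telescoping gives
$$\mathcal Sb=\sum_kU(-k\tau)w_k+\sum_iU(-(i+1)\tau)\,E_iK^{(i)}\sum_{k>i}b_k .$$
The last sum has norm at most $\sum_iB^i\|E_i\|\,\|b\|$. Since $r^2\ge h$, the doubly exponential decay in $i$ absorbs the factor $B^i$. The negligible terms remain negligible because $B^i\le h^{-C}$. This bounds $\mathcal R$.

The same identity for a single $b_k$, together with the unitarity of $U$, bounds $w_k$. ∎

For $n\in\mathbb N$, define the *observed sets*
$$\mathcal G_n^\pm(r)=\big\{\rho\in\Sigma_4:\ \pi\varphi_{\pm k\tau}\rho\in\omega_2\ \text{ and }\ rJ_{\pm k\tau}(\rho)\le\varepsilon_1\ \text{ for some }0\le k\le n\big\}.$$
They grow as $r$ decreases.

**Proposition 3.2.** *For $r\ge\sqrt h$ and $f\in L^2(M)$, uniformly in $n$,*
$$\|\mathbb 1_{\mathcal G_n^\pm(r)}\mathcal Tf\|\le C\Big(\sum_{k=0}^n\|U(\pm k\tau)f\|_{L^2(\omega)}^2\Big)^{1/2}+\big(Ce^{-c_1r^2/h}+\varrho_h\big)\|f\| .$$

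*Proof.* Let $b$ be carried by $\mathcal G_n^+(r)$, and split it according to the first admissible $k$. In Lemma 3.1, each $w_k$ is then supported in $\omega$. Moreover,
$$\langle\mathcal Tf,b\rangle=\sum_k\langle U(k\tau)f,w_k\rangle+\langle f,\mathcal R\rangle .$$
Apply the Cauchy–Schwarz inequality and take the supremum over $\|b\|=1$. The other sign is identical. ∎

### 3.2. Holes in the unobserved region

**Lemma 3.3.** *There are $\nu\in(0,1/2)$ and $C_2,r_0>0$ with the following property. If $\rho\in\Sigma_3$ and $C_2e^{-\chi n\tau}\le r\le r_0$, there is $a\in[-r,r]$ such that*
$$B(\rho+a'e_u,\,2\nu r)\subset\mathcal G_n^+(\nu r)\qquad\text{whenever }|a'-a|\le\nu r .$$
*The same holds with $e_s$ and $\mathcal G_n^-$.*

*Proof.* We first find $k\le n$, and a point $\rho'$ on the unstable arc of length $r$ issued from $\rho$, such that
$$\pi\varphi_{k\tau}\rho'\in\omega_1,\qquad rJ_{k\tau}(\rho')\le C_3 . \tag{3.1}$$
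Fix $\varepsilon_2\ll\varepsilon_1$, and let $l$ be the first integer with $rJ_{l\tau}(\rho)\ge\varepsilon_2$. Then $rJ_{l\tau}(\rho)\le C\varepsilon_2$.

Lemma 2.2, applied in both directions, shows that $J_{l\tau}$ is comparable to $J_{l\tau}(\rho)$ along the arc. The image of the arc at time $l\tau$ thus has length at least $c\varepsilon_2$. After a fixed number $k_0$ of further steps, it passes over $\omega_0$. If $l\le n-k_0$, this proves (3.1) with $k=l+k_0$.

Suppose instead that $l>n-k_0$. If $C_2$ is large, then $n\ge k_0$. The geodesic from $\rho$ must meet $\omega_0$ during $[0,(n-k_0)\tau]$. Otherwise Lemma 2.1 would give
$$rJ_{(n-k_0)\tau}(\rho)\ge cC_2e^{-\chi k_0\tau}\ge\varepsilon_2,$$
contrary to the definition of $l$. So (3.1) holds with $\rho'=\rho$.

By Lemma 2.2 and (3.1), we have $B(\rho',C\nu r)\subset\mathcal G_n^+(\nu r)$ for any fixed $C$, once $\nu$ is small. By continuity of $e_u$, we have $\rho'=\rho+ae_u+o(r)$ uniformly, with $|a|\le r$. This proves the claim for small $r_0$. Reversing time gives the stable case. ∎

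## 4. The local estimate

This section proves Theorem 1.4. We use two parameters,
$$\max\big(h,\ C_2^2e^{-2\chi n\tau}\big)\le\theta\le\theta_0,\qquad N=\theta/h .$$
We also use a small width $\sigma$. The constants are chosen in the following order:

1. $\nu$ and $c_1$, from Section 3;
2. $R$ and $L$, from Lemma A.1;
3. $\sigma$;
4. $\theta_0$, and a lower bound $N_0$ for $N$.

In this section, constants denoted by $C$ may depend on $\sigma$.

### 4.1. Step 1: Reduction to one variable

Fix $\rho=(x,\xi)\in\Sigma_3$. On $\mathbb R$, consider the Gaussians
$$g^\sigma_{X,\Xi}(z)=\Big(\frac N{\pi\sigma^2}\Big)^{1/4}\exp\Big(-\frac{N(z-X)^2}{2\sigma^2}+iN\Xi z\Big).$$
Let $\mathcal M_\rho$ be the unitary dilation by $\sqrt\theta$, followed by the semiclassical metaplectic operator of the matrix with columns $e_u,e_s$. With a fixed radial cutoff $\zeta$, set
$$\Psi_\rho G(y)=\zeta(y)\,(\pi h)^{-1/4}e^{i|\xi|y_1/h-y_1^2/2h}\,(\mathcal M_\rho G)(y_2).$$
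The operator $\Psi_\rho:L^2(\mathbb R)\to L^2(M)$ is uniformly bounded.

If $\sqrt\theta(|X|+|\Xi|)$ is small, $\Psi_\rho g^\sigma_{X,\Xi}$ is a Gaussian with center $\rho+\sqrt\theta(Xe_u+\Xi e_s)$. As this center tends to $\rho$, its shape tends to
$$\mathbb C(1,i)\oplus\mathbb C(\sigma e_u+i\sigma^{-1}e_s). \tag{4.1}$$

Define $v$ and $\hat v$ by
$$v(X)=N^{1/2}e^{-N\sigma^2X^2/2}\,\langle f,\Psi_\rho g^\sigma_{X,0}\rangle=\int\hat v(\Xi)\,e^{iNX\Xi}\,d\Xi .$$
A convolution of Gaussians gives, with $\sigma'=(\sigma^2+\sigma^{-2})^{1/2}$,
$$|\hat v(\Xi)|=C_\sigma N\exp\Big(-\frac{N\sigma^2\Xi^2}{2(1+\sigma^4)}\Big)\,\big|\langle f,\Psi_\rho g^{\sigma'}_{0,\,\Xi/(1+\sigma^4)}\rangle\big| . \tag{4.2}$$

The quantity we want to estimate is $\langle f,\psi_\rho\rangle$, where
$$\psi_\rho(y)=\zeta(y)(\pi h)^{-1/2}e^{i|\xi|y_1/h-|y|^2/2h}.$$
This function is the image under $\Psi_\rho$ of $\lambda N^{1/4}e^{-N\beta_\rho z^2/2}$. Here $|\lambda|\asymp1$, and $\beta_\rho$ lies in a fixed compact subset of $\{\operatorname{Re}\beta>0\}$.

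Define $\beta$ by $\sigma^2+(\sigma^2+\bar\beta)^{-1}=\beta_\rho^{-1}$. For small $\sigma$, it lies in a compact set $\mathcal B\subset\{\operatorname{Re}\beta>0\}$ independent of $\sigma$. A second convolution of Gaussians gives
$$|\langle f,\psi_\rho\rangle|\le C\Big|\int v(X)\,e^{-N\beta X^2/2}\,dX\Big| . \tag{4.3}$$
Let $R$ and $L$ be given by Lemma A.1 for $\nu$ and $\mathcal B$.

### 4.2. Step 2: Using the propagation estimate

For $b\in L^2(\mathcal P)$, put
$$\mathcal A_sb(\rho)=\int_{\mathcal P}\big(1+d(\alpha,\varphi_s\rho)^2/\theta\big)^{-3}|b(\alpha)|\,dm(\alpha).$$
By Schur's test, $\|\mathcal A_sb\|_{L^2(\Sigma_3,dm)}\le CN^2\|b\|$.

**An a priori bound.** If $\sqrt\theta|\Xi|$ is below a small constant, Lemma 2.3 at time $0$ bounds the scalar product in (4.2) by
$$C(1+|\Xi|)^6\,\mathcal A_0(\mathcal Tf)(\rho)+\varrho_h\|f\| .$$
For the other values of $\Xi$, the Gaussian factor in (4.2) has a negligible integral. Therefore
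$$\|\hat v\|_{L^1}\le CN\,\mathcal A_0(\mathcal Tf)(\rho)+\varrho_h\|f\| . \tag{4.4}$$

**Holes for $v$.** Let $s\in\tau\mathbb N$ be the first time at which $\sigma|j_s(\rho)|\ge1$. Then $s\le S$, where $S\in\tau\mathbb N$ depends only on $\sigma$. Also, $\sigma|j_s|$ is bounded independently of $\sigma$.

Let $|X|\le R$ and $\rho_X=\rho+\sqrt\theta Xe_u$. By (4.1), if $\theta_0$ is small, $d\varphi_s$ maps the shape of $\Psi_\rho g^\sigma_{X,0}$ into a compact set *independent of $\sigma$*. Lemma 2.3 thus gives, with $c_0$ independent of $\sigma$,
$$|\langle f,\Psi_\rho g^\sigma_{X,0}\rangle|\le C\int e^{-c_0d(\alpha,\varphi_s\rho_X)^2/h}\,|\mathcal TU(s)f(\alpha)|\,dm(\alpha)+\varrho_h\|f\| . \tag{4.5}$$

For $r\in[1,R]$, apply Lemma 3.3 at the point $\varphi_s\rho$ and at the scale $r'=\frac12r\sqrt\theta\,|j_s|$. This is allowed, since $\sqrt\theta\le r'\le r_0$. With the resulting number $a$, the interval
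$$I_r=\{X:\ |\sqrt\theta Xj_s-a|\le\nu r'\}\subset[-r,r]$$
has length $\nu r$. We have $\varphi_s\rho_X=\varphi_s\rho+\sqrt\theta Xj_se_u+O(\theta)$. Hence, for $X\in I_r$,
$$B(\varphi_s\rho_X,r_*)\subset\mathcal G_n^+(r_*),\qquad\text{where } r_*=\frac{\nu\sqrt\theta}{2\sigma}\le\nu r' .$$

Set
$$b_s^\pm=\big(\mathbb 1_{\mathcal G_n^\pm(r_*)}+e^{-c_0r_*^2/2h}\big)\,\mathcal TU(s)f .$$
Split the integral in (4.5) at distance $r_*$. For $H=\bigcup_{1\le r\le R}I_r$, we obtain
$$\|v\|_{L^1(H)}\le CN\,\mathcal A_sb_s^+(\rho)+\varrho_h\|f\| . \tag{4.6}$$

**A hole for $\hat v$.** Go backward to the first time $s'\in-\tau\mathbb N$ at which $\sigma'|j_{s'}|\le1$. Enlarging $S$, we have $|s'|\le S$. At this time, the Gaussians $\Psi_\rho g^{\sigma'}_{0,\Xi}$ with $|\Xi|\le1$ have shapes in a compact set independent of $\sigma$. The vector $e_s$ has been stretched by $|j_{s'}|^{-1}\ge1/\sigma$.

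Repeat the preceding argument with $e_s$, $\mathcal G_n^-$ and $r=1$. By (4.2), there is an interval $I\subset[-2,2]$ of length $\nu$ such that
$$\|\hat v\|_{L^1(I)}\le CN\,\mathcal A_{s'}b_{s'}^-(\rho)+\varrho_h\|f\| . \tag{4.7}$$

**Choice of $\sigma$.** We have $r_*^2/h=\nu^2N/(4\sigma^2)$. Fix $\sigma\le\nu/2$ so small that
$$\min(c_1,c_0/2)\,\frac{\nu^2}{4\sigma^2}\ge L+1 .$$
Proposition 3.2 then gives, for $s\in\tau\mathbb Z$ with $|s|\le S$,
$$\|b_s^\pm\|\le C\mathcal O+\big(Ce^{-(L+1)N}+\varrho_h\big)\|f\|,\qquad\text{where }\ \mathcal O^2=\sum_{|k|\tau\le n\tau+S}\|U(k\tau)f\|_{L^2(\omega)}^2 . \tag{4.8}$$

### 4.3. Step 3: A complex analysis argument

Apply Lemma A.1 to $v$, and use (4.3), (4.4), (4.6) and (4.7). For every $\rho\in\Sigma_3$, we get
$$|\langle f,\psi_\rho\rangle|\le CNe^{-N}\mathcal A_0(\mathcal Tf)(\rho)+CNe^{LN}\sum_{\pm}\ \sum_{s\in\tau\mathbb Z,\ |s|\le S}\mathcal A_sb_s^\pm(\rho)+e^{LN}\varrho_h\|f\| . \tag{4.9}$$

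The functions $\psi_\rho$ define the usual FBI transform on $M$. For $q\in C_c^\infty(T^*M)$, one has [WZ]
$$\int q\,|\langle f,\psi_\rho\rangle|^2\,dm=\langle\operatorname{Op}_h(q)f,f\rangle+o(1)\|f\|^2 .$$
Take $0\le q\le1$, supported in $\Sigma_3$ and equal to $1$ near $\Sigma_2$. Since $f=\mathbb 1_{[1/2,2]}(hA)f$, the $L^2(\Sigma_3,dm)$ norm of the left side of (4.9) is at least $\|f\|/2$ for small $h$. With (4.8), this gives
$$\|f\|\le CN^3e^{LN}\mathcal O+\big(CN^3e^{-N}+e^{LN}\varrho_h\big)\|f\| .$$

Fix $N_0$ so that $CN^3e^{-N}\le1/4$ for $N\ge N_0$. In the analytic case, $e^{LN}\varrho_h\le Ce^{(L\theta_0-c)/h}$, which tends to zero if $\theta_0$ is small. In the smooth case, it tends to zero if $N=N_0$. In both cases we conclude, for small $h$, that
$$\|f\|\le Ce^{(L+1)N}\mathcal O . \tag{4.10}$$

*End of the proof of Theorem 1.4.* Let $n$ be the largest integer with $2(n\tau+S)+\tau\le T$, and take
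$$\theta=\max\big(N_0h,\ C_2^2e^{-2\chi n\tau}\big).$$
If $T_1$ is large and $h_0$ is small, then $\theta\le\theta_0$ and $N\le N_0+Ce^{-\chi T}/h$. In the smooth case, the condition on $T$ gives $N=N_0$.

Apply (4.10) to $U(t)f$, square it, and integrate over $t\in[n\tau+S,\ n\tau+S+\tau]$. The observation times fill a subinterval of $[0,T]$, and the theorem follows. ∎

## 5. Applications

### 5.1. Observability for the wave equation

**Proposition 5.1.** *For $\chi$, $T$ and $\mu$ as in Theorem 1.3, every solution of (1.1) satisfies*
$$\|U_0\|_{\mathcal H^0}\le C\exp\big(C\mu e^{-\chi T}\big)\|u\|_{L^2((0,T)\times\omega)}+C\|(1-\Pi_\mu)U_0\|_{\mathcal H^0}. \tag{5.1}$$

*Proof.* Put $\mathcal E=\|U_0\|_{\mathcal H^0}$. Write
$$u(t)=U(t)f_++U(-t)f_-+a+a't,$$
where $a,a'$ are constants and $f_\pm$ have mean zero.

Let $m_h=m_I$ with $I=[2/3,7/4]$. For small $h$, this function is at least $1/2$ on $[3/4,3/2]$, and it is exponentially small outside $[1/2,2]$. Consequently, $\sum_hm_h(h\lambda)^2\le C$ for all real $\lambda$, the sum being over dyadic $h$. Set
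$$f_h=\mathbb 1_{[1/2,2]}(hA)\,m_h(hA)f_+,\qquad T_h=\min\big(T-2,\ T_1+\chi^{-1}\log(1/h)\big).$$
By the Gaussian decay of the kernel in (2.2), for $1\le t\le T_h+1$,
$$U(t)f_h=m_h(ih\partial_t)(\mathbb 1_{[0,T]}u)(t)+O_{L^2}(e^{-c/h}\mathcal E).$$

Let $h$ be dyadic, with $1/(2\mu)\le h\le h_1$. If $T_0$ is large, Theorem 1.4 applies on this time interval in both the analytic and the smooth case. It gives
$$\|f_h\|\le C\exp\big(Ce^{-\chi T}/h\big)\Big(\|m_h(ih\partial_t)(\mathbb 1_{[0,T]}u)\|_{L^2(\mathbb R\times\omega)}+e^{-c/h}\mathcal E\Big).$$
Increase $T_0$ so that $Ce^{-\chi T_0}\le c/2$. Sum the squares over $h$, using Plancherel's formula in time, and treat $f_-$ by conjugation. For a fixed small $h_1$, we obtain
$$\|\mathbb 1_{[2/h_1,\,\mu]}(A)U_0\|_{\mathcal H^0}\le C\exp\big(C\mu e^{-\chi T}\big)\|u\|_{L^2((0,T)\times\omega)}+\tfrac14\mathcal E .$$

It remains to treat finitely many modes. Assume also that $T_0>2\mathcal L$. We claim that
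$$\|\Pi_{2/h_1}U_0\|_{\mathcal H^0}\le C\|u\|_{L^2((0,T_0)\times\omega)}+\tfrac14\mathcal E .$$
Otherwise, a weak limit of normalized counterexamples would be a nonzero wave vanishing on $(0,T_0)\times\omega$. After regularization in time, this contradicts (1.3). Adding the two estimates proves (5.1). ∎

*Proof of the upper bounds in Theorems 1.1 and 1.2.* We have $\|(1-\Pi_\mu)U_0\|_{\mathcal H^0}\le\mu^{-1}\|U_0\|_{\mathcal H^1}$. So (5.1), with $\mu$ replaced by $C\mu$, gives both bounds for large $T$. In the remaining bounded range $T_*\le T\le T_0$ of Theorem 1.1, use (1.3) at time $T_*$ and the monotonicity of $\mathfrak C$. ∎

### 5.2. Approximate control

*Proof of Theorem 1.3.* Let $\Omega(Y,V)=\int_M(y_1v_0-y_0v_1)$, which puts $\mathcal H^1$ and $\mathcal H^0$ in duality. Let $V=(v,\partial_tv)$ be a free wave. Away from the constant mode, the free evolution is uniformly bounded on $\mathcal H^0$. Hence (5.1) gives
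$$|\Omega(Y_0,V(0))|\le C\|Y_0\|_{\mathcal H^1}\Big(e^{C\mu e^{-\chi T}}\|v\|_{L^2((0,T)\times\omega)}+\|(1-\Pi_\mu)V(T)\|_{\mathcal H^0}\Big).$$

By the Hahn–Banach theorem, there are $F$ with the stated bound and $Z$ with $\|Z\|_{\mathcal H^1}\le C\|Y_0\|_{\mathcal H^1}$ such that, for all $V$,
$$\Omega(Y_0,V(0))+\int_0^T\!\!\int_\omega Fv=\Omega\big(Z,(1-\Pi_\mu)V(T)\big).$$
The left side equals $\Omega(Y(T),V(T))$. Thus $Y(T)=(1-\Pi_\mu)Z$. ∎

### 5.3. Lower bounds

Let $\chi>\chi_+$. By ergodic decomposition and Birkhoff's theorem, there is $\rho_0\in S^*M$ whose geodesic stays at positive distance from $\omega$ and satisfies
$$J_T(\rho_0)\le Ce^{\chi T}\qquad\text{for all }T\ge0 .$$
In curvature $-1$, any geodesic at positive distance from $\omega$ has this property with $\chi=1$. Decrease $\tau$ so that this distance exceeds $4\tau$. Lemmas 2.2, 2.3 and 3.1 remain valid.

Choose $t_0\in[0,T]$ with $J_{t_0}(\rho_0)=J_T(\rho_0)^{1/2}$, and put $\rho=\varphi_{t_0}\rho_0$. Write $t^*=\min(t,T-t)$. By (2.1),
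$$J_{t-t_0}(\rho)\le Ce^{\chi T/2-\gamma t^*}\qquad\text{for }0\le t\le T .$$

Take $\alpha\in\mathcal P$ over $\rho$, and let $u(t)=U(t-t_0)e_\alpha$ with $h=C_0/\mu$. Then $\|U_0\|_{\mathcal H^0}\ge c$ and $\|U_0\|_{\mathcal H^1}\le C/h$. If $C_0$ is large, (1.2) therefore gives
$$\mathfrak C(T,\mu)\,\|u\|_{L^2((0,T)\times\omega)}\ge c/2 . \tag{5.2}$$

Fix $t$ and set $r=\varepsilon e^{-\chi T/2+\gamma t^*}$, with $\varepsilon$ small. If $\mu\ge Ce^{\chi T}$ with $C$ large, then $r\ge\sqrt h$. Write $t-t_0=\pm(k\tau+t')$ with $0\le t'<\tau$.

Expand $U(\pm t')e_\alpha$ by Lemma 2.3. Discard the coefficients at distance more than $r$ from $\varphi_{\pm t'}\rho$; their norm is $O(e^{-cr^2/h})$. By Lemma 2.2, we may apply Lemma 3.1 to the rest, with the single index $k$. Its main term is supported within distance $3\tau$ of $\pi\varphi_t\rho_0$, hence outside $\omega$. Thus
$$\|u(t)\|_{L^2(\omega)}\le C\exp\big(-c\mu e^{-\chi T}e^{2\gamma t^*}\big)+\varrho_h .$$

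Integrating in time, and using $T\le C\log\mu$, we find
$$\|u\|_{L^2((0,T)\times\omega)}\le C\exp\big(-c\mu e^{-\chi T}\big)+\varrho_h . \tag{5.3}$$
In the analytic case, $\varrho_h=O(e^{-c\mu})$. Then (5.2) and (5.3) prove item 2 of Theorem 1.1.

In the smooth case, apply (5.3) with an exponent $\chi'\in(\chi_+,\chi)$ and with $T=\chi^{-1}\log\mu$. The right side is $O(\mu^{-\infty})$, which proves item 2 of Theorem 1.2. ∎

## Appendix A. Elementary complex analysis

Beurling's gap theorem states that a nonzero finite measure cannot vanish on a long system of intervals if its Fourier transform vanishes on an interval. We need a version with finitely many intervals and exponential errors.

**Lemma A.1.** *Let $0<\nu<1/2$, and let $\mathcal B\subset\{\operatorname{Re}\beta>0\}$ be compact. There are $R,L,C\ge1$ with the following property. Let $N\ge1$ and $v(x)=\int\hat v(\xi)e^{iNx\xi}\,d\xi$, with $\hat v\in L^1$. Assume that:*

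- *$H\subset[-R,R]$ contains a subinterval of $[-r,r]$ of length $\nu r$, for each $r\in[1,R]$;*
- *$I\subset[-2,2]$ is an interval of length $\nu$.*

*Then, for $\beta\in\mathcal B$,*
$$\Big|\int v(x)e^{-N\beta x^2/2}\,dx\Big|\le Ce^{-N}\|\hat v\|_{L^1}+Ce^{LN}\big(\|v\|_{L^1(H)}+\|\hat v\|_{L^1(I)}\big).$$

*Proof.* By homogeneity, it suffices to bound the left side by $Ce^{-N}$ when
$$\|\hat v\|_{L^1}\le1,\qquad \|v\|_{L^1(H)}+\|\hat v\|_{L^1(I)}\le e^{-LN}.$$
We take $L=1+\nu^2R/32$ and choose $R$ at the end.

Let $\xi_0$ be the center of $I$, and let $a=\nu/2$. Define
$$v_\pm(z)=\int_{\pm(\xi-\xi_0)\ge a}\hat v(\xi)\,e^{iNz(\xi-\xi_0)}\,d\xi,\qquad \pm\operatorname{Im}z\ge0 .$$
These functions are holomorphic in the open half-planes and continuous up to the real axis. They satisfy $|v_\pm(z)|\le e^{-aN|\operatorname{Im}z|}$. On the real axis,
$$|v_++v_--e^{-iN\xi_0x}v|\le e^{-LN}. \tag{A.1}$$
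In particular, $\|v_++v_-\|_{L^1(H)}\le Ce^{-LN}$.

*Smallness above one hole.* Let $I_r\subset H\cap[-r,r]$ have length $\nu r$, and put $\ell=\nu r/4$. Take $x_0$ in the middle half of $I_r$. Set
$$y_0=\frac{\nu}{16N}\le\frac\ell4,\qquad z_0=x_0+iy_0,\qquad w(z)=e^{-aN(z-x_0)^2/\ell}.$$
Let $\Gamma$ be the boundary of the rectangle $|\operatorname{Re}z-x_0|<\ell$, $|\operatorname{Im}z|<\ell/2$. Let $W=v_+$ above the real axis and $W=-v_-$ below it. Cauchy's formula on the two halves of the rectangle gives
$$2\pi i\,v_+(z_0)w(z_0)=\int_\Gamma\frac{Ww}{z-z_0}\,dz+\int_{x_0-\ell}^{x_0+\ell}\frac{(v_++v_-)w}{x-z_0}\,dx .$$
On $\Gamma$ we have $|Ww|\le e^{-aN\ell/4}$ and $|z-z_0|\ge\ell/4$. The last integral is $O(Ne^{-LN})$, and $|w(z_0)|\ge1$. Hence
$$|v_+(x_0+iy_0)|\le Ce^{-\nu^2rN/32}. \tag{A.2}$$

*Adding the scales.* For $\beta\in\mathcal B$ and $z=x\pm i$, we have
$$\big|e^{iN\xi_0z-N\beta z^2/2}\big|\le e^{N(C'-c'x^2)}, \tag{A.3}$$
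where $C',c'>0$ depend only on $\mathcal B$. Fix $X_0$ with $c'X_0^2\ge C'+2$.

Let $r_j=(8/\nu)^j$ for $j\ge0$, and take $R=r_J$. For $1\le j\le J$, remove $[-r_{j-1},r_{j-1}]$ from the middle half of $I_{r_j}$. The remaining sets are disjoint and have measure at least $\nu r_j/4$.

Consider the Poisson kernel of the half-plane $\operatorname{Im}z>y_0$ at a point $x+i$ with $|x|\le X_0$. On the $j$-th set it is at least $c/r_j^2$, with $c$ depending only on $X_0$. The function $\log|v_+|$ is subharmonic and nonpositive. By (A.2), each scale therefore contributes the same amount:
$$\log|v_+(x+i)|\le C-c\,\nu^3JN,\qquad |x|\le X_0 .$$
The same bound holds for $v_-(x-i)$. Choose $J$ so that $c\,\nu^3J\ge C'+1$.

Finally, shift the contour in $\int v_\pm(x)\,e^{iN\xi_0x-N\beta x^2/2}\,dx$ to the line $\operatorname{Im}z=\pm1$. Use (A.3), together with the last bound where $|x|\le X_0$ and with $|v_\pm|\le1$ elsewhere. Both integrals are $O(e^{-N})$. Estimate (A.1) completes the proof. ∎
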